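\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[center]{titlesec}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ln}{\mathcal{L}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hs}{\mathcal{H}^s}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ta}{\tilde{\mathfrak{a}}}
\newcommand{\hp}{\hat{\mathbf{p}}}
\renewcommand{\vec}[1]{\mathbf{#1}}

\title{\textbf{A short proof of Khintchine's divergence theorem\\ for affine subspaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

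\begin{abstract}
\noindent We give elementary proofs of Alvey's Khintchine and Jarn\'ik type theorems for affine subspaces. The Khintchine type theorem follows in about a page from Minkowski's theorem and a greedy choice of disjoint balls. The argument needs no Diophantine condition, so it proves the conjecture that every affine subspace is of Khintchine type for divergence. The Hausdorff measure theorem, and with it the dimension formula, follows from Minkowski's theorem and the pigeonhole principle. Neither proof uses Fourier analysis, ubiquitous systems or a mass transference theorem.
\end{abstract}

\section{Introduction}

Write $|\cdot|$ for the sup norm and $\lVert\cdot\rVert$ for the corresponding distance to the integer lattice. Given $\psi:\N\to\R^+$, let $W(\psi)$ be the set of $\vec{y}\in\R^d$ such that $\lVert q\vec{y}\rVert<\psi(q)$ for infinitely many $q\in\N$. For $\psi(q)=q^{-1/d}$ this set is all of $\R^d$, by Dirichlet's theorem. Khintchine \cite{Kh} showed that for decreasing (that is, non-increasing) $\psi$ it has full measure exactly when $\sum\psi(q)^d$ diverges.

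A submanifold of $\R^d$ is of \textit{Khintchine type for divergence} if almost all of its points lie in $W(\psi)$ whenever $\psi$ is decreasing and this series diverges. Beresnevich \cite{Ber} established the property for analytic non-degenerate manifolds. Ram\'irez, Simmons and S\"uess \cite{RSS} state the conjecture that all affine subspaces have it. They prove it for affine coordinate subspaces of dimension at least two, and for coordinate lines under a Diophantine condition. Alvey \cite{Alv} treated tilted subspaces under a multiplicative Diophantine condition, building on the convergence theory of Huang and Liu \cite{HL}. Huang \cite{Hu} later weakened that condition by means of the large sieve.

To state these conditions, let $1\le n<d$ and $m=d-n$; the case $n=d$ is classical. Up to a permutation of the coordinates, an $n$-dimensional affine subspace has the form
$$\Ln=\{(\vec{x},\vec{x}\fa+\vec{a}_0):\vec{x}\in\R^n\},\qquad
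\ta=\begin{bmatrix}\vec{a}_0\\ \fa\end{bmatrix}\in\textup{Mat}_{n+1,m}.$$
Let $\omega(\fa)$ and $\sigma(\ta)$ be the infima of those $\omega$ and $\sigma$ for which, respectively,
$$\prod_{u=1}^n\lVert\vec{j}\cdot\textup{row}_u(\fa)\rVert\gg|\vec{j}|^{-\omega}
\qquad\text{and}\qquad
\lVert\vec{j}\,\ta^T\rVert\gg|\vec{j}|^{-\sigma}$$
for all nonzero $\vec{j}\in\Z^m$. Dirichlet's theorem, and the fact that each factor in the product is at most $\lVert\vec{j}\,\ta^T\rVert$, give
\begin{equation}\label{exponents}
\frac{m}{n+1}\le\sigma(\ta)\le\frac{\omega(\fa)}{n}.
\end{equation}
The subspace $\Ln$ is known to be of Khintchine type for divergence if $\omega(\fa)<dn$ \cite[Theorem 1]{Alv}, and more generally if $\sigma(\ta)<d$ \cite[Theorem 2.1]{Hu}. Our proof uses neither condition.

\begin{theorem}\label{khintchine}
Every affine subspace of $\R^d$ of positive dimension is of Khintchine type for divergence.
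\end{theorem}

The proof in \cite{Alv} counts rational points near $\Ln$ using Selberg's polynomials and an estimate from \cite{HL}. It deduces that these points form a ubiquitous system, applies the general theorems of \cite{BDV}, and then removes a lower bound on $\psi$ by a convergence argument. We need none of these steps. Among the balls around rational points near $\Ln$ we select a disjoint family, whose total volume is necessarily finite. Minkowski's theorem shows that this volume would be infinite if the non-approximable points had positive measure.

We also prove the Hausdorff measure version. By \eqref{exponents}, the next statement contains \cite[Theorem 2]{Alv}, where the hypothesis is $\omega(\fa)<\frac{n(d-n+s)}{n+1-s}$.

\begin{theorem}\label{jarnik}
Let $0\le s\le n$, suppose that $\sigma(\ta)<\frac{d-n+s}{n+1-s}$, and let $\psi$ be decreasing. Then
\begin{equation}\label{series}
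\Hs(W(\psi)\cap\Ln)=\Hs(\Ln)\qquad\text{whenever}\qquad\sum_{q=1}^\infty\psi(q)^{d-n+s}q^{n-s}=\infty.
\end{equation}
\end{theorem}

The use of $\sigma(\ta)$ in place of $\omega(\fa)$ follows Huang \cite{Hu}, who also proves Jarn\'ik type theorems, so for Theorem \ref{jarnik} we claim only the proof. For $s<n$ it does require a count of rational points, but a comparison of volumes supplies it. There is a further reason to avoid ubiquity here: in part of the range of Theorem \ref{jarnik}, the ubiquity statement used in \cite{Alv} fails. An example is given at the end of Section \ref{covers}.

Writing $W(\tau)$ for $W(\psi)$ with $\psi(q)=q^{-\tau}$, we recover the dimension formula of \cite{Alv}.

\begin{corollary}\label{dimension}
If $\tau\ge1/d$ and $\sigma(\ta)<1/\tau$, and in particular if $\tau\ge 1/d$ and $\omega(\fa)<n/\tau$, then
$$\dim W(\tau)\cap\Ln=n-\frac{\tau d-1}{\tau+1}.$$
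\end{corollary}

For $\tau<1/m$ the lower bound holds on every $C^2$ submanifold, by \cite{BLVV}.

Several ingredients are borrowed. The greedy selection is that of Vitali's covering lemma. The system of linear forms in Section \ref{selection} is the one used in \cite{RSS,BLVV,Alv}, and the integration over the levels of $\psi$ is a continuous form of the partial summation in \cite[Section 2]{RSS}. Lemma \ref{count} extends the lattice argument of \cite[Section 4]{RSS}. Bounding the cost of dyadic covers inside every cube is the approach of Falconer \cite{Fal}; see also He \cite{He}. What appears to be new is the use of the selection in Proposition \ref{null}, and the use of differences of rational points to control covers in Lemma \ref{thin} and Proposition \ref{free}. Theorem \ref{khintchine} depends only on Section \ref{selection}.

\section{Selection of rational points}\label{selection}

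Let $I=[0,1]^n$, let $\lambda$ be Lebesgue measure, and take balls to be open balls in the sup norm. We write $\hp=(q,\vec{p})\in\Z\times\Z^n$ and set
$$\J(\psi)=\{\hp: q\ge1,\ \vec{p}/q\in I,\ \lVert\hp\ta\rVert<\psi(q)\},\qquad
B_{\hp}=B\left(\frac{\vec{p}}{q},\frac{\psi(q)}{q}\right).$$
Each $q$ occurs in finitely many elements of $\J(\psi)$. Let $\Lambda(\psi)$ be the set of $\vec{x}\in I$ lying in $B_{\hp}$ for infinitely many $\hp\in\J(\psi)$. The map $f(\vec{x})=(\vec{x},\vec{x}\fa+\vec{a}_0)$ is bi-Lipschitz, and the identity
\begin{equation}\label{identity}
q(\vec{x}\fa+\vec{a}_0)=\hp\ta+(q\vec{x}-\vec{p})\fa
\end{equation}
shows that
\begin{equation}\label{lift}
f(\Lambda(\psi))\subseteq W\big((1+n|\fa|)\psi\big)\cap\Ln.
\end{equation}

We use Minkowski's theorem in the following form \cite[Chapter III]{Cas}. If $L_1,\dots,L_k$ are real linear forms in $k$ variables, and $c_1,\dots,c_k>0$ have product $|\det(L_1,\dots,L_k)|$, then some nonzero integer vector satisfies $|L_1|\le c_1$ and $|L_i|<c_i$ for $i\ge2$.

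\begin{proposition}\label{null}
Let $\psi\le1$ decrease to $0$, with $\sum\psi(q)^d=\infty$. Then the set
$$E(\psi)=\{\vec{x}\in I:|q\vec{x}-\vec{p}|\ge4\psi(q)\text{ for all }\hp\in\J(\psi)\}$$
has measure zero.
\end{proposition}

\begin{proof}
Run through $\J(\psi)$ in order of non-decreasing $q$, and keep $\hp$ if $B_{\hp}$ is disjoint from all the balls kept before it. Let $\J^*$ be the set of vectors kept. Their balls are disjoint subsets of $[-1,2]^n$, so
\begin{equation}\label{packing}
\sum_{\hp\in\J^*}\left(\frac{\psi(q)}{q}\right)^n<\infty.
\end{equation}
For $0<\delta<1$ let $Q=Q(\delta)=\#\{q\in\N:\psi(q)\ge\delta\}$. We claim that
\begin{equation}\label{key}
\lambda(E(\psi))\,Q(\delta)\,\delta^m\le1+4^n\sum_{\hp\in\J^*,\ \psi(q)\ge\delta}q^{-n}.
\end{equation}
This is trivial if $Q\delta^m\le1$. Otherwise put $\theta=(Q\delta^m)^{-1/n}<1$, and let $\vec{x}\in E(\psi)$. Minkowski's theorem gives a nonzero $(q,\vec{p},\vec{r})\in\Z\times\Z^n\times\Z^m$ with
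$$0\le q\le Q,\qquad|q\vec{x}-\vec{p}|<\theta,\qquad|\hp\ta-\vec{r}|<\delta.$$
Since $\theta,\delta<1$, we have $q\ne0$ and $\vec{p}/q\in I$. Also $\delta\le\psi(q)$, so $\hp\in\J(\psi)$. Hence $B_{\hp}$ meets $B_{\hp'}$ for some $\hp'=(q',\vec{p}')\in\J^*$ with $q'\le q$, possibly $\hp$ itself. Using first that $\psi$ decreases and then that $\vec{x}\in E(\psi)$, we get
$$\left|\vec{x}-\frac{\vec{p}'}{q'}\right|<\frac{\theta}{q}+\frac{2\psi(q')}{q'}\le\frac{\theta}{q'}+\frac12\left|\vec{x}-\frac{\vec{p}'}{q'}\right|.$$
Thus $E(\psi)$ is covered by the balls $B(\vec{p}'/q',2\theta/q')$ with $\hp'\in\J^*$ and $q'\le Q$. Adding their volumes gives \eqref{key}.

Multiply \eqref{key} by $\delta^{n-1}$ and integrate over $0<\delta<1$. The result is
$$\frac{\lambda(E(\psi))}{d}\sum_{q=1}^\infty\psi(q)^d\le\frac1n+\frac{4^n}{n}\sum_{\hp\in\J^*}\left(\frac{\psi(q)}{q}\right)^n.$$
The right side is finite by \eqref{packing}, so $\lambda(E(\psi))=0$.
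\end{proof}

\section{Counting estimates}\label{counting}

In this section and the next, $0<s<n$ and $\ta$ satisfies the hypothesis of Theorem \ref{jarnik}. Fix $\sigma$ and $0<\epsilon<\min\{1,s\}$ such that
\begin{equation}\label{parameters}
\max\left\{\sigma(\ta),\frac{m}{n+1-s}\right\}<\sigma<\frac{\sigma+\epsilon}{1-\epsilon}<\frac{m+s}{n+1-s}.
\end{equation}
Implied constants depend only on $\ta$, $s$, $\sigma$ and $\epsilon$, and cubes have sides parallel to the axes. We count the points of
$$P(\delta)=\{\vec{v}\in\Z^{n+1}:\lVert\vec{v}\ta\rVert<\delta\}$$
with a classical transference inequality of Khintchine and Mahler. We include the standard inductive proof (compare \cite{LLS}).

\begin{lemma}\label{transference}
Let $\Gamma$ be a lattice in $\R^k$. If every nonzero vector of the dual lattice $\Gamma^*$ has Euclidean length at least $M$, then every point of $\R^k$ is within Euclidean distance $k^2/M$ of $\Gamma$.
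\end{lemma}

\begin{proof}
The case $k=0$ is trivial. By Minkowski's theorem, a lattice of covolume $V$ has a nonzero vector of length at most $\sqrt{k}\,V^{1/k}$. As $\Gamma$ and $\Gamma^*$ have reciprocal covolumes, some nonzero $\vec{b}\in\Gamma$ has length at most $k/M$. The projection of $\Gamma$ to $\vec{b}^\perp$ is a lattice with dual $\Gamma^*\cap\vec{b}^\perp$. By induction every point is within $(k-1)^2/M$ of $\Gamma+\R\vec{b}$, and therefore within $k^2/M$ of $\Gamma$.
\end{proof}

\begin{lemma}\label{count}
There is a constant $C\ge1$ such that, for $0<\delta\le1$, every cube in $\R^{n+1}$ of side $R\ge C\delta^{-\sigma}$ contains $\asymp R^{n+1}\delta^m$ points of $P(\delta)$. Moreover, for all $\delta>0$ and $R\ge1$,
\begin{equation}\label{upper}
\#\{\vec{v}\in P(\delta):|\vec{v}|\le R\}\ll R^{n+1}\big(\delta^m+R^{-m/\sigma}\big).
\end{equation}
\end{lemma}

\begin{proof}
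Let $\vec{v},\vec{i}$ range over $\Z^{n+1}$ and $\vec{r},\vec{j}$ over $\Z^m$. The lattices
$$\Gamma=\left\{\left(\frac{\vec{v}}{R},\frac{\vec{v}\ta-\vec{r}}{\delta}\right)\right\},\qquad
\Gamma^*=\left\{\big(R(\vec{i}-\vec{j}\,\ta^T),\ \delta\vec{j}\big)\right\}$$
are dual. A nonzero vector of $\Gamma^*$ has length at least $C$ if $\vec{j}=\vec{0}$. If $t=\delta|\vec{j}|>0$, its length is $\gg\max\{Ct^{-\sigma},t\}\ge C^{1/(1+\sigma)}$. So for $C$ large, Lemma \ref{transference} puts each Voronoi cell of $\Gamma$ within $1/4$ of its center. The cells have volume $R^{-n-1}\delta^{-m}$, so a box with sides of length $1$ or $2$ contains $\asymp R^{n+1}\delta^m$ points of $\Gamma$. Apply this to the product of $(-1,1)^m$ with the given cube scaled by $1/R$. Each $\vec{v}\in P(\delta)$ corresponds to between $1$ and $2^m$ vectors $\vec{r}$, and the first claim follows.

For \eqref{upper}, increase $\delta$ to $\max\{\delta,(C/R)^{1/\sigma}\}$. Use the first claim if this number is at most $1$, and the trivial bound otherwise.
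\end{proof}

From now on a \textit{dyadic cube} is a half-open dyadic subcube of $[0,1)^n$, and $\ell(D)$ denotes the side of $D$.

\begin{definition}
A family $\D$ of dyadic cubes is \textit{thin} if $\sum_{D\in\D,\,D\subseteq B}\ell(D)^s\le\ell(B)^s$ for every dyadic cube $B$.
\end{definition}

The next lemma bounds the number of rational points that a thin family can contain. Given $Q\ge1$, $0<\delta\le1$ and $X\subseteq I$, put
$$\mathcal{N}(X)=\#\{\hp\in P(\delta):Q/2<q\le Q,\ \vec{p}/q\in X\},\qquad N=Q^{n+1}\delta^m.$$

\begin{lemma}\label{thin}
Let $\mathcal{F}$ be a thin family of cubes of one side $\ell$, and let $1\le K\le\min\{1/\ell,\,Q\delta^\sigma\}$. Then
$$\sum_{D\in\mathcal{F}}\mathcal{N}(D)\ll K\,\#\mathcal{F}+K^{s-n}N.$$
\end{lemma}

\begin{proof}
Put $H=Q/K$, so that $H\ge Q\ell$ and $H\ge\delta^{-\sigma}$. Let $\vec{x}_D$ be the center of $D$. The vectors counted by $\mathcal{N}(D)$ satisfy $|\vec{p}-q\vec{x}_D|\le Q\ell/2$, and at least $\mathcal{N}(D)/K$ of them have $q$ in a single interval of length $H$. Subtracting one of these from each of them shows that $\mathcal{N}(D)\le K\,\#V_D$, where
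$$V_D=\{\vec{v}=(q,\vec{p})\in P(2\delta):|q|\le H,\ |\vec{p}-q\vec{x}_D|\le Q\ell\}.$$
Every $\vec{v}\in V_D$ has $|\vec{v}|\le|q|+Q\ell\le2H$. If $\vec{v}$ also lies in $V_{D'}$, then $|q||\vec{x}_D-\vec{x}_{D'}|\le2Q\ell$, and hence $|\vec{v}||\vec{x}_D-\vec{x}_{D'}|\le3Q\ell$. For a fixed $\vec{v}\ne\vec{0}$, the cubes $D$ with $\vec{v}\in V_D$ therefore lie in $O(1)$ dyadic cubes of side $O(Q\ell/|\vec{v}|)$. Since $\mathcal{F}$ is thin, there are $\ll(Q/|\vec{v}|)^s$ of them. Thus
$$\sum_{D\in\mathcal{F}}\mathcal{N}(D)\ll K\,\#\mathcal{F}+KQ^s\sum_{\substack{\vec{v}\in P(2\delta)\\0<|\vec{v}|\le2H}}|\vec{v}|^{-s}.$$
Split the last sum into dyadic ranges of $|\vec{v}|$ and apply \eqref{upper}. As $n+1-s>m/\sigma$, the sum is $\ll H^{n+1-s}(\delta^m+H^{-m/\sigma})\ll H^{n+1-s}\delta^m$. Finally, $KQ^sH^{n+1-s}\delta^m=K^{s-n}N$.
\end{proof}

\section{Dyadic covers}\label{covers}

Given a family $\D$ of dyadic cubes, call a dyadic cube \textit{free} if no member of $\D$ contains it. The following proposition will produce a point of $\Lambda(\psi)$ outside every member of a thin family.

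\begin{proposition}\label{free}
Let $\psi\le1$ be decreasing, with all its values powers of $2$, and let the series in \eqref{series} diverge. Let $\D$ be thin and let $B$ be free. Then there are $\hp\in\J(\psi)$ with $q$ arbitrarily large such that $B_{\hp}$ contains a free cube whose closure lies in $B$.
\end{proposition}

\begin{proof}
Let $Q$ run over $1,2,4,\dots$, and put $\delta=\psi(Q)$ and $\rho=\delta/Q$. The numbers $\rho$ are distinct powers of $2$. Since $\psi$ decreases, $\sum_QN\rho^s=\sum_QQ^{n+1-s}\delta^{m+s}$ diverges. Call $Q$ \textit{good} if $\rho^{-\epsilon}\le Q\delta^\sigma$. Any other $Q$ has $\delta<Q^{-(1-\epsilon)/(\sigma+\epsilon)}$, so by \eqref{parameters} its term is at most a fixed negative power of $Q$. Hence
\begin{equation}\label{good}
\sum_{Q\text{ good}}N\rho^s=\infty.
\end{equation}

Fix $0<\eta<1$, small in terms of $\lambda(B)$ as specified below. The members of $\D$ that meet $B$ are proper subcubes of $B$. As $\D$ is thin, their total volume is at most $(\ell(B)/2)^{n-s}\ell(B)^s=2^{s-n}\lambda(B)$. Only finitely many have side greater than $\eta$. So the interior of $B$ contains a finite union $F$ of closed cubes that avoids all members of side greater than $\eta$ and has $\lambda(F)\gg\lambda(B)$.

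The region $\{(y,y\vec{x}):Q/2<y\le Q,\ \vec{x}\in F\}$ is the dilate by $Q$ of a fixed polyhedral region of volume $\gg\lambda(B)$. For good $Q$ we have $\delta^{-\sigma}\le Q^{1-\epsilon}$. So when $Q$ is good and large, at least half of the region can be filled with disjoint cubes of side $C\delta^{-\sigma}$, and Lemma \ref{count} gives
\begin{equation}\label{lower}
\mathcal{N}(F)\gg\lambda(B)N.
\end{equation}

Each $\hp$ counted here belongs to $\J(\psi)$. The dyadic cube of side $\rho$ containing $\vec{p}/q$ lies in $B_{\hp}$, and for large $Q$ its closure lies in $B$. Suppose the proposition fails. Then for large $Q$ none of these cubes is free, so each such $\vec{p}/q$ lies in some $D\in\D$ with $\rho\le\ell(D)\le\eta$. For each side $\ell$ in this range, apply Lemma \ref{thin} to the members of $\D$ of side $\ell$, with
$$K=K_\ell=\min\left\{\frac1\ell,\ \frac{\ell}{\eta\rho}\right\}^{\epsilon}.$$
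This is allowed for good $Q$, because $1\le K_\ell\le\ell^{-\epsilon}\le\min\{1/\ell,\rho^{-\epsilon}\}$. Summing two geometric series gives $\sum_\ell K_\ell^{s-n}\ll\eta^{\epsilon(n-s)}$. By \eqref{lower}, all large good $Q$ therefore satisfy
$$\lambda(B)N\ll\eta^{\epsilon(n-s)}N+\sum_{D\in\D,\ \ell(D)\ge\rho}\left(\frac{\ell(D)}{\eta\rho}\right)^\epsilon.$$
The implied constant does not depend on $\eta$, so we may take $\eta$ small enough at the outset that the first term on the right is absorbed by the left side. Multiplying by $\eta^\epsilon\rho^s$ and summing over the large good $Q$, we obtain
$$\eta^\epsilon\lambda(B)\sum_QN\rho^s\ll\sum_{D\in\D}\ell(D)^\epsilon\sum_{Q:\ \rho\le\ell(D)}\rho^{s-\epsilon}\ll\sum_{D\in\D}\ell(D)^s\le1.$$
This contradicts \eqref{good}.
\end{proof}

\begin{remark}
Take $d=3$, $n=2$, $s=3/5$, $\psi(q)=q^{-3/2}$ and $\vec{a}_0=0$, and let $\omega(\fa)=1$, as holds for almost every $\fa$. The hypotheses of \cite[Theorem 2]{Alv} are satisfied. In this case \cite[Proposition 1]{Alv} asserts that balls of radius $\asymp Q^{-3/4}$ about the points $\vec{p}/q$, with $\hp\in\J(\psi/2)$ and $q\asymp Q$, cover a fixed proportion of $I$. However, $\lVert\hp\ta\rVert$ does not depend on $q$, so by \eqref{upper} only $O(Q^{1/2})$ numerators $\vec{p}$ occur. The centers lie on $O(Q^{1/2})$ lines through the origin, and the balls cover an area $O(Q^{-1/4})$. So that proposition fails here, although the theorem deduced from it is true.
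\end{remark}

\section{Proof of main theorems}

If $\psi$ does not tend to $0$, then $W(\psi)=\R^d$ by Dirichlet's theorem and both theorems are trivial. Multiplying $\psi$ by a positive constant, or rounding its values down to powers of $2$, does not affect the divergence of either series. By \eqref{lift}, we may therefore work with $\Lambda(\psi)$, and assume that $\psi\le1$ decreases to $0$ through powers of $2$.

\begin{proof}[Proof of Theorem \ref{khintchine}]
Let $\vec{x}\in I\setminus\Lambda(\psi)$. The ratio
$$\max\{|q\vec{x}-\vec{p}|,\lVert\hp\ta\rVert\}/\psi(q)$$
is less than $1$ for only finitely many $\hp\in\J(\psi)$. It never vanishes on $\J(\psi)$, since it would then vanish at all positive multiples of some $\hp$. So it is at least $4/k$ on $\J(\psi)$ for some $k\in\N$, which gives $\vec{x}\in E(\psi/k)$. By Proposition \ref{null}, $\Lambda(\psi)$ has full measure in $I$.

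This proves the theorem for the part of $\Ln$ above $I$. An integer translation preserves $W(\psi)$ and only changes $\vec{a}_0$, so the same holds above every integer translate of $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jarnik}]
The case $s=n$ follows from Theorem \ref{khintchine}, and for $s=0$ the hypothesis cannot hold, by \eqref{exponents}. Let $0<s<n$. We must show that $\Hs(\Lambda(\psi))=\infty$.

Let $B_0$ be a dyadic cube, and let $\mathcal{C}$ be a family of dyadic subcubes of $B_0$ with $\sum_{S\in\mathcal{C}}\ell(S)^s<\ell(B_0)^s$. We claim that $\mathcal{C}$ does not cover $\Lambda(\psi)\cap B_0$. Put $\nu(B)=\sum_{S\in\mathcal{C},\,S\subseteq B}\ell(S)^s$, and let $\D$ consist of the maximal dyadic cubes $D$ with $\nu(D)\ge\ell(D)^s$. These cubes are disjoint, every member of $\mathcal{C}$ lies in one of them, and $B_0$ is free. A cube that is not free contains no member of $\D$ except possibly itself, while a free cube $B$ satisfies
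$$\sum_{D\in\D,\ D\subseteq B}\ell(D)^s\le\nu(B)<\ell(B)^s.$$
So $\D$ is thin.

Proposition \ref{free} now gives free cubes $B_1,B_2,\dots$ with $\overline{B_i}\subseteq B_{i-1}$ and $B_i\subseteq B_{\hp_i}$, where $\hp_i\in\J(\psi)$ and $q_i\to\infty$. Their common point belongs to $\Lambda(\psi)\cap B_0$. It lies in no $D\in\D$, since such a $D$ would contain $B_i$ for large $i$. This proves the claim.

Apply the claim to each of the $2^{kn}$ cubes $B_0$ of side $2^{-k}$. Every cover of $\Lambda(\psi)\cap[0,1)^n$ by dyadic cubes $S$ of side at most $2^{-k}$ then has $\sum\ell(S)^s\ge2^{k(n-s)}$. A set of small diameter $r>0$ meets at most $2^n$ dyadic cubes of side in $(r,2r]$. Hence $\Hs(\Lambda(\psi))\gg2^{k(n-s)}$ for every $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dimension}]
The stated dimension is $s=\frac{n+1-m\tau}{1+\tau}$, which lies in $(0,n]$ by \eqref{exponents} and $\tau\ge1/d$. We have $\frac{m+s}{n+1-s}=\frac1\tau$, and the series in \eqref{series} is the harmonic series. So Theorem \ref{jarnik} gives the lower bound.

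For the upper bound we may assume that $s<n$ and restrict $\vec{x}$ to a bounded set. Suppose that $\lVert qf(\vec{x})\rVert<q^{-\tau}$ with $Q/2<q\le Q$. By \eqref{identity}, $\vec{x}$ is within $O(Q^{-1-\tau})$ of a point $\vec{p}/q$ with $|\hp|\ll Q$ and $\lVert\hp\ta\rVert\ll Q^{-\tau}$. Since $\sigma<1/\tau$, there are $O(Q^{n+1-m\tau})=O(Q^{(1+\tau)s})$ such points by \eqref{upper}. Summing over large powers $Q$ of $2$ shows that $\mathcal{H}^{s'}(W(\tau)\cap\Ln)=0$ for every $s'>s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alv} D. C. Alvey, \textit{A Khintchine type theorem for affine subspaces}, arXiv:2002.06221 (2020). Statements are quoted from the arXiv version.

\bibitem{Ber} V. Beresnevich, \textit{Rational points near manifolds and metric Diophantine approximation}, Ann. of Math. 175 (2012), 187--235.

\bibitem{BDV} V. Beresnevich, D. Dickinson and S. Velani, \textit{Measure theoretic laws for lim sup sets}, Mem. Amer. Math. Soc. 179 (2006), no. 846.

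\bibitem{BLVV} V. Beresnevich, L. Lee, R. C. Vaughan and S. Velani, \textit{Diophantine approximation on manifolds and lower bounds for Hausdorff dimension}, Mathematika 63 (2017); arXiv:1712.03761.

\bibitem{Cas} J. W. S. Cassels, \textit{An Introduction to the Geometry of Numbers}, Springer, 1959.

\bibitem{Fal} K. J. Falconer, \textit{Sets with large intersection properties}, J. London Math. Soc. 49 (1994), 267--280.

\bibitem{He} Y. He, \textit{A unified approach to mass transference principle and large intersection property}, Adv. Math. (2025).

\bibitem{Hu} J.-J. Huang, \textit{Extremal affine subspaces and Khintchine--Jarn\'ik type theorems}, Geom. Funct. Anal. 34 (2024); arXiv:2208.04255.

\bibitem{HL} J.-J. Huang and J. J. Liu, \textit{Simultaneous approximation on affine subspaces}, Int. Math. Res. Not. (2021); arXiv:1811.06531.

\bibitem{Kh} A. Khintchine, \textit{Zur metrischen Theorie der diophantischen Approximationen}, Math. Z. 24 (1926), 706--714.

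\bibitem{LLS} J. C. Lagarias, H. W. Lenstra, Jr. and C. P. Schnorr, \textit{Korkin--Zolotarev bases and successive minima of a lattice and its reciprocal lattice}, Combinatorica 10 (1990), 333--348.

\bibitem{RSS} F. A. Ram\'irez, D. S. Simmons and F. S\"uess, \textit{Rational approximation of affine coordinate subspaces of Euclidean space}, Acta Arith. 177 (2017); arXiv:1510.05012.

\end{thebibliography}

\end{document}
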